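\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\gf}{\g_{\rm fin}}
\newcommand{\ko}{\mathbf k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ca}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\Fun}{\mathcal F}
\newcommand{\bR}{\mathbf R}
\newcommand{\Ob}{\mathbb O}
\newcommand{\de}{\mathfrak d}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\tens}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rn}{R^{\rm norm}}
\newcommand{\gen}[1]{\langle #1\rangle}
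\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title[Duality data and monoidal equivalences]{Duality data and monoidal equivalences\\ for quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_q'(\g)$ be a quantum affine algebra of arbitrary type, and let $\gf$ be the simply-laced Lie algebra attached to it by Kashiwara, Kim, Oh and Park. We prove that the categories of finite-dimensional integrable modules over two quantum affine algebras are monoidally equivalent if and only if their Lie algebras $\gf$ are isomorphic. In particular, the correspondence between the untwisted and twisted categories $\Ca_Q^{(1)}$ and $\Ca_Q^{(2)}$ extends to the whole module categories. More generally, the rigid abelian category generated by a strong duality datum of type $A$, $D$ or $E$ depends only on the Dynkin diagram. We deduce that the KLR-type duality functor of every such datum is an equivalence, and that the braid group acts on the Hernandez--Leclerc category by monoidal autoequivalences.
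\end{abstract}

\maketitle

\section*{Introduction}

Let $\Ca_\g$ be the category of finite-dimensional integrable modules over a quantum affine algebra $U_q'(\g)$. In \cite{KKK1}, Kang, Kashiwara and Kim constructed KLR-type duality functors from modules over quiver Hecke algebras to $\Ca_\g$. For a Dynkin quiver $Q$ of type $X_N=A_N$ or $D_N$, functors
\[\Fun_Q^{(r)}\colon\Rep(R)\to\Ca_Q^{(r)}\subset\Ca_{X_N^{(r)}}\qquad(r=1,2)\]
were studied in \cite{KKK2,KKKO2}. Kang, Kashiwara, Kim and Oh proved in \cite{KKKO2} that $\Fun_Q^{(2)}$ is faithful and gives a ring isomorphism $K(\Ca_Q^{(1)})\simeq K(\Ca_Q^{(2)})$ preserving simple classes. They conjectured that both functors are equivalences. This was proved by Fujita \cite{Fu} in the untwisted simply-laced types, and by Naoi \cite{Na} for the categories $\Ca_Q$ of all types.

The category $\Ca_Q$ contains finitely many fundamental modules and is not stable under duals. For $\Ca_\g$, and for its Hernandez--Leclerc subcategory $\Ca_\g^0$ \cite{HL1}, the known comparisons between different types concern Grothendieck rings, simple classes and $q$-characters. See \cite{He,FQ,NW} for the twisted types and \cite{KKO,FHOO} for the untwisted non-simply-laced types.

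In \cite{KKOP2}, Kashiwara, Kim, Oh and Park attached to $\g$ a simply-laced simple Lie algebra $\gf$:
\[
\begin{array}{c|ccccc}
\g&X_N^{(r)}\ (X=A,D,E)&B_n^{(1)}&C_n^{(1)}&F_4^{(1)}&G_2^{(1)}\\\hline
\gf&X_N&A_{2n-1}&D_{n+1}&E_6&D_4
\end{array}
\]
They conjectured there that two quantum affine algebras have equivalent module categories if and only if they have the same $\gf$. In \cite{KKOP4} they conjectured that the braid group action on the quantum Grothendieck ring lifts to $\Ca^0_\g$, and announced such a lift on a graded model of $\Ca_\g^0$ in type $A^{(1)}$.

In this paper, we prove the following results, for all affine types.
\begin{enumerate}[{\rm(i)}]
\item $\Ca_\g$ and $\Ca_{\g'}$ are monoidally equivalent if and only if $\gf\simeq\g'_{\rm fin}$. The same holds for $\Ca_\g^0$ and $\Ca^0_{\g'}$ (Theorem~\ref{thm:class}).
\item The equivalence $\Ca_{X_N^{(1)}}\to\Ca_{X_N^{(2)}}$ can be chosen to take $\Fun_Q^{(1)}$ to $\Fun_Q^{(2)}$ (Corollary~\ref{cor:F}).
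\item The duality functor of every strong duality datum $\cD$ of type $A$, $D$ or $E$ is an equivalence onto $\Ca_\cD$ (Corollary~\ref{cor:F}).
\item The reflections of a complete duality datum lift to monoidal autoequivalences of $\Ca_\g^0$, which satisfy the braid relations up to monoidal isomorphism (Theorem~\ref{thm:braid}).
\end{enumerate}
All of them follow from Theorem~\ref{thm:main}. We prove the ``only if'' part of (i) for monoidal equivalences only, not for equivalences of abelian categories. The conjecture in \cite[\S5]{KKOP4} asks for functors attached to all root modules, with further properties; (iv) treats the modules of a duality datum and the braid relations.

The proof has two main steps. First, the homomorphisms between tensor products of affinizations of the modules in $\cD$ and their duals depend only on the Cartan matrix. Second, every module is a quotient of a sum of truncations of such products. The theory of abelian envelopes \cite{Co,CEOP} then produces the functor.

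Note that the operators $\tau_s$ of the first step are those of \cite{KKK1}. Lemma~\ref{lem:local}(i) lifts the boson relation of \cite{HL2}, of which Qunell \cite{Qu} gave a diagrammatic categorification. The second step uses the cell ideals of \cite{BN}, as \cite{Na} does, and imitates Lusztig's description of the modified quantum group by products of lowest and highest weight modules.

Section 1 recalls R-matrices and duality data and states the main theorem. Section 2 carries out the first step. Section 3 constructs the equivalence, and Section 4 derives its consequences. The second step is postponed to Section 5.

\section{Quantum affine algebras and duality data}

\subsection{R-matrices}
We follow the conventions of \cite{KKKO2}. The base field $\ko$ is the algebraic closure of $\mathbb C(q)$, we write $U=U_q'(\g)$, and all functors are $\ko$-linear. The right dual $\D M$ of a module $M$ comes with an evaluation $\ev\colon M\tens\D M\to\one$ and a coevaluation $\one\to\D M\tens M$.

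For a unit $x$ of a commutative $\ko$-algebra, $M_x$ is obtained by extending scalars and multiplying the actions of $e_0,f_0$ by $x,x^{-1}$. We have $\D^2M\simeq M_{\tilde p}$ for a positive power $\tilde p$ of $q$. For a formal variable $z$ we set
\[M(z)=M_{\exp z}\quad(\text{over }\ko[[z]]),\qquad M^{(n)}=M(z)/z^nM(z).\]
Tensor products of modules over power series rings are always completed.

An \emph{R-matrix} for simple modules $M,N$ is a non-zero homomorphism $R(t)\colon M(t)\tens N\to N\tens M(t)$ over $\ko((t))$. Then $R(z-w)$ intertwines $M(z)\tens N(w)$ and $N(w)\tens M(z)$. Its \emph{order} $\ord R$ is the largest $o$ such that $t^{-o}R(t)$ has no pole. We use the following facts.
\begin{enumerate}[{\rm(R1)}]
\item \cite{Kas,KKOP1} R-matrices are invertible and unique up to a scalar. The normalized ones, which preserve the product of dominant extremal vectors, satisfy the Yang--Baxter equation and $\Rn_{N,M}(-t)\Rn_{M,N}(t)=1$. If $r,r'$ are R-matrices of order $0$ for $(M,N)$ and $(N,M)$, then $r'(-t)r(t)$ is a scalar, whose order is denoted by $\de(M,N)$. We have $\de(\D M,\D N)=\de(M,N)$, and $\de(M,N_x)=0$ for all but finitely many $x\in\ko^\times$.
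\item \cite{KKKO1,KKOP1} A simple module $M$ is \emph{real}, i.e., $M\tens M$ is simple, if and only if $\End(M\tens M)=\ko$. In this case $\Rn_{M,M}(0)=\id$. If $M$ or $N$ is real, then $M\tens N$ has a simple head $M\nabla N$, and $\Hom(M\tens N,N\tens M)=\ko\,r(0)$. The image of $r(0)$ is $M\nabla N$ and is the socle of $N\tens M$. If moreover $\de(M,N)=1$, then $M\tens N$ has length two.
\item \cite{KKOP1,KKOP2} There is a map $\mathsf E$ from simple modules to an orthogonal sum of copies of the root lattice of $\gf$ such that
\[(\mathsf E(M),\mathsf E(N))=\sum_{m\in\Z}(-1)^{m+1}\de(M,\D^mN),\]
and $\Ext^1(M,N)=0$ unless $\mathsf E(M)=\mathsf E(N)$.
\end{enumerate}

\subsection{Duality data}\label{ss:data}
Let $\mathsf C=(c_{ij})_{i,j\in J}$ be a simply-laced Cartan matrix. We allow $J$ to be infinite.

\begin{definition}[\cite{KKOP3}]
A family $\cD=\{L_i\}_{i\in J}$ of real simple modules is a \emph{strong duality datum} of type $\mathsf C$ if, for all $m\in\Z$,
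\[\de(L_i,\D^mL_i)=\delta(m=\pm1),\qquad \de(L_i,\D^mL_j)=-c_{ij}\,\delta(m=0)\quad(i\ne j).\]
\end{definition}

Let $\Ca_\cD$ be the smallest full subcategory containing $\one$ and the $L_i$ that is stable under subquotients, extensions and tensor products. Let $\gen\cD$ be the smallest one that is also stable under $\D^{\pm1}$.

Join two fundamental modules $V(\varpi_i)_x$ when their $\de$ is non-zero. The components of this graph are countable, stable under $\D$, and spectral shifts of each other. One of them generates $\Ca^0_\g$. Choose $\Omega\subset\ko^\times$ with $1\in\Omega$ whose shifts of this component give every component once. Then $|\Omega|=|\ko|$. The simple modules in the category generated by a set of components are those whose Drinfeld polynomials are supported on it. Simple modules supported on disjoint sets of components have $\de=0$ (see \cite{HL1,KKOP1,KKOP2}).

By \cite{KKOP3}, every $\Ca_\g^0$ contains \emph{complete} duality data, and those used in \cite{KKK2,KKKO2} are examples. We only need that a complete datum $\cD$ is strong, has type $\gf$, and satisfies $\gen\cD=\Ca_\g^0$. For $\Omega'\subset\Omega$, the family $\cD^{\Omega'}=\{(L_i)_x\}_{i\in J,\,x\in\Omega'}$ is then a strong datum whose type is a sum of $|\Omega'|$ copies of $\mathsf C$. We have $\gen{\cD^\Omega}=\Ca_\g$.

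Suppose that $\g$ is untwisted and simply-laced. A Dynkin quiver $Q$ with a height function gives fundamental modules $V_Q(\al)$, indexed by the positive roots, and a complete datum $\cD_Q=\{V_Q(\al_i)\}$. The following is known \cite{HL2,KKK2,Fu}.
\begin{enumerate}[{\rm(Q1)}]
\item The fundamental modules in $\Ca_\g^0$ are the $\D^mV_Q(\al)$. If $\al$ is not simple, then $V_Q(\al)\simeq V_Q(\gamma)\nabla V_Q(\beta)$ for some positive roots with $\beta+\gamma=\al$.
\item The poles of the normalized R-matrices of $\cD_Q$ give the quiver opposite to $Q$. The duality functor of $\cD_Q$ is an equivalence $\Rep(R)\to\Ca_{\cD_Q}$. Here $\Rep(R)$ is the category of finite-dimensional modules over the quiver Hecke algebra on which the $x_k$ act nilpotently.
\end{enumerate}

\subsection{The main theorem}
A \emph{normalization} of a strong datum $\cD$ is a family $\bR=(R_{ij})$ of R-matrices for the pairs $(L_i,L_j)$ with
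\[R_{ji}(-t)R_{ij}(t)=1,\qquad R_{ii}(0)=\id.\]
Its \emph{orders} are $o_{ij}=\ord R_{ij}$, and we set $r_{ij}=t^{-o_{ij}}R_{ij}$. The normalized R-matrices are an example. For $i\ne j$ we may multiply $R_{ij}$ by $t^n$ and $R_{ji}$ by $(-t)^{-n}$. Hence two data of the same type always have normalizations with the same orders.

Let $P$ be a $U$-module that is finite over a power series ring with maximal ideal $\m$. For an exact functor $\Phi$ we write $\Phi(P)=\varprojlim\Phi(P/\m^nP)$. A monoidal equivalence $\Phi$ \emph{carries} $(\cD,\bR)$ to $(\cD',\bR')$ if there are $\ko[[z]]$-linear isomorphisms $\Phi(L_i(z))\simeq L_i'(z)$ under which $\Phi(r_{ij}(z-w))=r'_{ij}(z-w)$.

\begin{theorem}\label{thm:main}
Let $\mathsf C$ be a direct sum of at most $|\ko|$ copies of an indecomposable Cartan matrix of type $A$, $D$ or $E$. Let $\cD\subset\Ca_\g$ and $\cD'\subset\Ca_{\g'}$ be strong duality data of type $\mathsf C$, where $\g$ and $\g'$ are arbitrary. Let $\bR,\bR'$ be normalizations with the same orders. Then there is a monoidal equivalence $\gen\cD\to\gen{\cD'}$ carrying $(\cD,\bR)$ to $(\cD',\bR')$. It is unique up to monoidal isomorphism.
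\end{theorem}

\section{Coinvariants of tensor products}

Throughout this section, $(\cD,\bR)$ is a normalized strong datum of any type $\mathsf C$.

\subsection{Crossings and caps}
A \emph{letter} is a pair $a=(i,m)\in J\times\Z$, and $m$ is its \emph{level}. We set $a^\pm=(i,m\pm1)$ and $L_a=\D^mL_i$.

For $f\colon A\tens B\to B\tens A$, define $f^\sharp\colon B\tens\D A\to\D A\tens B$ by
\[(\ev\tens1)(1\tens f^\sharp)=(1\tens\ev)(f\tens1).\]
This operation is bijective, and $f^{\sharp\sharp}$ is the transpose of $f$. If each factor keeps its variable, it takes R-matrices to R-matrices of the same order.

The family $\bR$ extends uniquely to R-matrices $R_{a,b}$, for all letters $a,b$, such that $R_{b,a}$ is the inverse of $R_{a,b}$ and $R_{b,a^+}=R_{a,b}^\sharp$. Indeed, inversion is an involution commuting with $\sharp^2$. The group with these relations is $\Z^2\rtimes\Z/2$. It acts on pairs of letters, with $\Z^2$ translating the two levels freely. So the only constraint is $R_{ji}(-t)R_{ij}(t)=1$.

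The $R_{a,b}$ satisfy the Yang--Baxter equation, and $R_{a,a}(0)=\id$ by transposition. By construction,
\begin{equation}\label{eq:pass}
(\ev\tens1)(1\tens R_{c,a^+})(R_{c,a}\tens1)=1\tens\ev
\end{equation}
on $L_c(w)\tens L_a(z)\tens_{\ko[[z]]}L_{a^+}(z)$. Thus a factor passes through an evaluation and, by adjunction, through a coevaluation. The orders $o(a,b)=\ord R_{a,b}$ satisfy
\begin{equation}\label{eq:ord}
o(a,b)+o(b,a)=-\de(L_a,L_b),\qquad o(b,a^+)=o(a,b).
\end{equation}
Hence they depend only on $\mathsf C$ and the $o_{ij}$. Set $r_{a,b}=t^{-o(a,b)}R_{a,b}$.

For a word $X=(a_1,\dots,a_n)$, let $\Ob=\ko[[z_1,\dots,z_n]]$, with maximal ideal $\m$, and set
\[\widehat X=L_{a_1}(z_1)\tens\cdots\tens L_{a_n}(z_n),\qquad L_X=\widehat X/\m\widehat X.\]
Let $H(X)$ be the largest quotient of $\widehat X$ on which $U$ acts trivially. It is a finite $\Ob$-module. We use three kinds of $U$-linear maps out of $\widehat X$. All of them are linear over the symmetric power series.
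\begin{itemize}
\item The \emph{crossing} $r_s$ applies $r_{a_s,a_{s+1}}(z_s-z_{s+1})$ and then exchanges the names of $z_s$ and $z_{s+1}$. Its target is the module of the word with the positions $s,s+1$ exchanged.
\item We set $\tau_s=r_s$ if $a_s\neq a_{s+1}$, and $\tau_s=(z_{s+1}-z_s)^{-1}(r_s-1)$ otherwise. The division is possible because $R_{a,a}(0)=\id$.
\item If $a_{s+1}=a_s^+$, the \emph{cap} $\ev_s$ sets $z_s=z_{s+1}=z$ and evaluates these two factors. Its target is $\widehat Y[[z]]$, where $Y$ is $X$ without the positions $s,s+1$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $c$ be a letter of higher level than $a$.
\begin{enumerate}[{\rm(i)}]
\item The map $r_1\colon\widehat{(c,a)}\to\widehat{(a,c)}$ is bijective if $c\ne a^+$. If $c=a^+$, it is injective with cokernel $\ev_1\colon\widehat{(a,a^+)}\to\ko[[z]]$.
\item On $\widehat{(c,a,a^+)}$ we have $\ev_1\tau_2r_1=\ev_2$.
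\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $c\ne a^+$, then $\de(L_c,L_a)=0$. If $c=a^+$, then $\de(L_c,L_a)=1$. So $r_1$ is injective, and its cokernel is killed by $z_1-z_2$. The cokernel is therefore $N(z)$, where $N$ is the cokernel of $r_{a^+,a}(0)$. By (R2), $N$ is the head $\one$ of $L_a\tens L_{a^+}$.

(ii) By \eqref{eq:ord}, $o(c,a)+o(c,a^+)=-\de(L_c,L_a)$. Let $w$ be the variable of $c$ in the target. Then \eqref{eq:pass} gives
\[\ev_1r_2r_1=(w-z)^{\de(L_c,L_a)}\ev_2.\]
This proves the case $c\ne a^+$. If $c=a^+$, then $\ev_1r_1=0$. Hence $(w-z)\ev_1\tau_2r_1=\ev_1r_2r_1$, and we cancel $w-z$.
\end{proof}

\begin{lemma}\label{lem:rot}
If the last letter of a word $X$ has minimal level, then $\Hom(L_X,\one)=\Ext^1(L_X,\one)=0$.
\end{lemma}

\begin{proof}
Write $L_X=B\tens L_{(i,m)}$, and let $j\in\{0,1\}$. Adjunction gives
\[\Ext^j(B\tens L_{(i,l)},\one)\simeq\Ext^j(B,L_{(i,l-1)})\simeq\Ext^j(L_{(i,l-2)}\tens B,\one).\]
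For $l\le m$, the module $L_{(i,l-2)}$ commutes with $B$. Put $N=L_{(i,m-1)}$. By iteration,
\[\Ext^j(L_X,\one)\simeq\Ext^j(B,N_x)\qquad\text{for }x=1,\ \tilde p^{-1},\ \tilde p^{-2},\dots.\]

The dimension of $\Ext^j(B,N_x)$ is upper semicontinuous in $x\in\ko^\times$. Indeed, the finitely many generators and relations of $U$ express this space as the cohomology of a complex of matrices over $\ko[x^{\pm1}]$. So it suffices to find one $x$ for which it vanishes. For all but countably many $x$, the root $\mathsf E(N_x)$ is orthogonal to $\mathsf E(S)$ for every composition factor $S$ of $B$. By (R3), any such $x$ will do.
\end{proof}

\subsection{The structure of $H(X)$}
A \emph{matching} of $X$ is a partition $p$ of its positions into pairs $s<u$ with $a_u=a_s^+$. Let $I_p\subset\Ob$ be generated by the corresponding differences $z_s-z_u$. Set $\Ob_p=\Ob/I_p$, and let $K_p$ be its fraction field.

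If $X$ is non-empty, let $s$ be the last position of minimal level, and put $a=a_s$ and $T=\{u>s\mid a_u=a^+\}$. For $u\in T$, let $X_{[u]}$ be $X$ without the positions $s,u$, and define
\[\epsilon_u=\ev_s\tau_{s+1}\cdots\tau_{u-1}\colon\widehat X\to\widehat{X_{[u]}}[[z]].\]

\begin{proposition}\label{prop:H}\hfill
\begin{enumerate}[{\rm(i)}]
\item For non-empty $X$, the map $\epsilon=(\epsilon_u)\colon H(X)\to\bigoplus_{u\in T}H(X_{[u]})[[z]]$ is bijective.
\item The $\Ob$-module $H(X)$ has a filtration whose quotients are the $\Ob_p$, one for each matching $p$.
\item $\varinjlim_l\Ext^1(\widehat X/\m^l\widehat X,\one)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the empty word, (ii) and (iii) are clear. Otherwise, for $s\le u\le n$, let $X_u$ be obtained from $X$ by moving $a$ from position $s$ to position $u$. By Lemma~\ref{lem:local}(i), the map $r_{u-1}\colon\widehat{X_u}\to\widehat{X_{u-1}}$ is bijective if $u\notin T$. For $u\in T$ we have an exact sequence
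\begin{equation}\label{eq:ses}
0\to\widehat{X_u}\xrightarrow{r_{u-1}}\widehat{X_{u-1}}\xrightarrow{\ev_{u-1}}\widehat{X_{[u]}}[[z]]\to0.
\end{equation}
Let $\iota_u=r_s\cdots r_{u-1}\colon\widehat{X_u}\to\widehat X$, and let $F_u\subset H(X)$ be the image of $H(X_u)$. This is an $\Ob$-submodule. We have $F_s=H(X)$, and $F_n=0$ by Lemma~\ref{lem:rot} and Nakayama's lemma. For $u\in T$, Lemma~\ref{lem:local}(ii) gives
\[\epsilon_u\iota_{u-1}=\ev_s(\tau_{s+1}r_s)\cdots(\tau_{u-1}r_{u-2})=\ev_{u-1}.\]
Thus $\epsilon_u$ kills $F_u$. Since taking coinvariants is right exact, \eqref{eq:ses} shows that the composite
\[H(X_{u-1})/r_{u-1}H(X_u)\twoheadrightarrow F_{u-1}/F_u\xrightarrow{\epsilon_u}H(X_{[u]})[[z]]\]
is bijective. So both arrows are bijective, and (i) follows by triangularity. Every matching pairs $s$ with an element of $T$, so (ii) follows by induction on $n$.

By the Artin--Rees lemma, the functor $P\mapsto\varinjlim\Ext^1(P/\m^lP,\one)$ takes \eqref{eq:ses} to a sequence that is exact in the middle. It vanishes on $\widehat{X_n}$ by Lemma~\ref{lem:rot}, and on $\widehat{X_{[u]}}[[z]]$ by induction. This proves (iii).
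\end{proof}

For a matching $p$, we define a $U$-invariant $\Ob$-linear map $\pi_p\colon\widehat X\to K_p$. Use the $R_{a,b}$ to rearrange the factors until the members of each pair are adjacent, never exchanging two members of one pair. Then evaluate all pairs. The R-matrices involved are invertible over the localization of $\Ob$ at $I_p$, so $\pi_p\ne0$. By the Yang--Baxter equation and \eqref{eq:pass}, the result is independent of the choices, and a pair may be evaluated as soon as its members are adjacent.

Set $G(X)=\bigoplus_pK_p$ and $\pi=(\pi_p)\colon H(X)\to G(X)$. Let $\Sigma$ be the set of symmetric series that lie in no $I_p$. Since $\Ob$ is finite over the symmetric series, $\Sigma^{-1}\Ob_p=K_p$. By Proposition~\ref{prop:H}(ii), the map $\pi$ is therefore injective and induces an isomorphism $\Sigma^{-1}H(X)\simeq G(X)$.

\begin{proposition}\label{prop:lattice}
The submodule $\pi(H(X))\subset G(X)$ depends only on $X$, $\mathsf C$ and the orders $o_{ij}$.
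\end{proposition}

\begin{proof}
Let $\sigma$ exchange the positions, and the variables, with indices $v$ and $v+1$. For a matching $p$ of $\sigma X$, the definition of $\pi_p$ gives
\begin{equation}\label{eq:univ}
\pi_p\,r_v=\begin{cases}\sigma\circ(z_v-z_{v+1})^{-o(a_v,a_{v+1})}\,\pi_{\sigma p}&\text{if }\{v,v+1\}\notin p,\\0&\text{if }\{v,v+1\}\in p.\end{cases}
\end{equation}
The second case holds because $\ev_vr_v=0$. If $a_v=a_{v+1}$, then no $p$ contains $\{v,v+1\}$, and $\pi_p\tau_v=(z_{v+1}-z_v)^{-1}(\pi_pr_v-\pi_p)$. Finally, $\pi_{p'}\ev_v=\pi_{p'\cup\{\{v,v+1\}\}}$.

Hence $\Sigma^{-1}\epsilon$ is identified with a bijection
\[\epsilon^G\colon G(X)\to\bigoplus_{u\in T}\ \bigoplus_{p'}\operatorname{Frac}\bigl(\Ob_{p'}[[z]]\bigr),\]
where $p'$ runs over the matchings of $X_{[u]}$. This bijection is given by formulas that involve only the numbers $o(a,b)$. By Proposition~\ref{prop:H}(i), $\pi(H(X))$ is the inverse image of $\bigoplus_u\pi(H(X_{[u]}))[[z]]$ under $\epsilon^G$. We conclude by induction on the length of $X$.
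\end{proof}

\subsection{Comparison of two data}
Let $(\cD',\bR')$ have the same type and the same orders as $(\cD,\bR)$. We mark its objects with primes. By Proposition~\ref{prop:lattice}, there are unique $\Ob$-linear isomorphisms
\[\theta\colon H(X)\to H'(X)\qquad\text{with }\pi'\theta=\pi.\]
They commute with crossings by \eqref{eq:univ}.

We consider two more operations. For words $X,Y,Z$, the projection $\widehat Z\to H(Z)$ induces
\[\nu\colon H(XZY)\to H(XY)\tens H(Z).\]
Next let $W=X\,(a^+,a)\,Y$. Let $u,u+1$ be the positions of the inserted letters, and put $\partial=z_u-z_{u+1}$. The coevaluation of $L_a(z)$ induces
\[\kappa\colon H(XY)[[z]]\to H(W)/\partial H(W).\]

\begin{lemma}\label{lem:cup}
The maps $\theta$ commute with $\nu$ and $\kappa$.
\end{lemma}

\begin{proof}
The target of $\nu$ is filtered by the modules $\Ob_{p\sqcup p'}$, where $p$ and $p'$ are matchings of $XY$ and $Z$. So the maps $\pi_p\tens\pi_{p'}$ are jointly injective on it. Since $(\pi_p\tens\pi_{p'})\nu=\pi_{p\sqcup p'}$, the claim for $\nu$ follows.

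No matching $p$ of $W$ contains $\{u,u+1\}$. Hence $H(W)/\partial H(W)$ is filtered by the modules $\Ob/\mathfrak q_p$, where $\mathfrak q_p=I_p+(\partial)$. Let $x$ and $y$ be the partners of $u$ and $u+1$ in $p$. The prime $\mathfrak q_p$ determines the set $B=\{x,y,u,u+1\}$ and all other pairs of $p$. The levels at $x$ and $y$ have different parities, so $\mathfrak q_p$ determines $p$. Thus the $\mathfrak q_p$ are distinct primes of equal height. It suffices to prove $\theta\kappa=\kappa'\theta$ after localizing at each of them, and there the target has length one.

If $\mathfrak q_p$ is not in the support of $H(XY)[[z]]$, both sides vanish. Otherwise, replacing the two pairs in $B$ by $\{x,y\}$ gives a matching $\bar p$ of $XY$. The subword of $W$ on $B$ is then one of
\[(a,\underline{a^+,a},a^+),\qquad(a^-,a,\underline{a^+,a}),\qquad(\underline{a^+,a},a^+,a^{++}),\]
where the inserted letters are underlined. In each case the two pairs in $B$ do not cross. So we may compute $\pi_p$ by moving all other factors to the right of $B$ and applying two caps to $B$, using only R-matrices that are invertible at $\mathfrak q_p$.

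It follows that $\pi_p$ reduces modulo $\partial$ to an isomorphism from the localized target onto the residue field of $\mathfrak q_p$. The other factors pass through the coevaluation, and the zigzag identity gives $\pi_p\kappa=\pi_{\bar p}$. The same holds for $\cD'$. Hence $\pi'_p\theta\kappa=\pi_{\bar p}=\pi'_p\kappa'\theta$.
\end{proof}

Let $\cU_\cD\subset\Ca_\g$ be the full subcategory of direct summands of finite sums of modules $L_{a_1}^{(l_1)}\tens\cdots\tens L_{a_n}^{(l_n)}$.

\begin{proposition}\label{prop:U}
The category $\cU_\cD$ is stable under duals. There is a monoidal equivalence $\cU_\cD\to\cU_{\cD'}$ that sends $L_a^{(l)}$ to $L_a'^{(l)}$. It preserves the action of $z$, the projections $L_a^{(l+1)}\to L_a^{(l)}$, and the maps induced by the $r_{a,b}$.
\end{proposition}

\begin{proof}
The right dual of $L_a^{(l)}$ is $L_{a^+}^{(l)}$. The evaluation is the cap followed by extraction of the coefficient of $z^{l-1}$. The coevaluation is that of $L_a$ multiplied by $\sum_jz_1^jz_2^{l-1-j}$, an element killed by $z_1-z_2$ modulo $(z_1^l,z_2^l)$.

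For $A=\bigotimes_sL_{a_s}^{(l_s)}$, the space $E(A)=\Hom(A,\one)$ is the dual of $H(X)/(z_1^{l_1},\dots,z_n^{l_n})H(X)$. So $\theta$ gives bijections $E(A)\simeq E(A')$. For two such products $A,B$, we identify $\Hom(A,B)$ with $E(A\tens\D B)$. The monoidal structure then reads as follows.
\begin{itemize}
\item The identity of $A$ is a nested family of evaluations.
\item The tensor product of $f\in E(A\tens\D B)$ and $f_1\in E(A_1\tens\D B_1)$ is obtained by nesting $f_1$ inside $f$. This is dual to $\nu$.
\item The composite of $f\in E(A\tens\D B)$ and $g\in E(B\tens\D C)$ is $f\tens g$ preceded by the coevaluation of $B$. This is built from $\nu$, $\kappa$ and multiplication by elements of $\Ob$.
\end{itemize}
By Lemma~\ref{lem:cup}, $\theta$ respects all three. It thus defines a fully faithful monoidal functor, which extends to sums and summands. The last assertion holds because $\theta$ is $\Ob$-linear and commutes with caps and crossings.
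\end{proof}

\section{The equivalence}

Call a module \emph{elementary} if it is a tensor product of modules $V^{(l)}$, where each $V$ is fundamental with an arbitrary spectral parameter. The following theorem is proved in Section~\ref{sec:gen}.

\begin{theorem}\label{thm:gen}
If $\g$ is untwisted and simply-laced, then every module in $\Ca_\g$ is a quotient of a finite direct sum of elementary modules.
\end{theorem}

\begin{corollary}\label{cor:gen}
For such a $\g$ and $\cD_0=\cD_Q^{\Omega'}$, every module in $\gen{\cD_0}$ is a quotient of an object of $\cU_{\cD_0}$.
\end{corollary}

\begin{proof}
Let $A\to M$ be a homomorphism with $A$ elementary and $M\in\gen{\cD_0}$. Factors from different components commute. So $A\simeq A_1\tens A_0$, where $A_0$ involves only the components given by $\Omega'$, and $A_1$ only the others. The image of the adjoint map $A_1\to M\tens\D^{-1}A_0$ has only trivial composition factors, so it is a trivial module. Hence $A\to M$ factors through a sum of copies of $A_0$.

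By (Q1), each fundamental module $V$ occurring in $A_0$ is a quotient of some $L_{a_1}\tens\cdots\tens L_{a_n}$. Then $V^{(l)}$ is a quotient of $L_{a_1}^{(l)}\tens\cdots\tens L_{a_n}^{(l)}$. Now apply Theorem~\ref{thm:gen}.
\end{proof}

A \emph{tensor category} is a $\ko$-linear abelian rigid monoidal category with $\End(\one)=\ko$.

\begin{theorem}[{\cite[Corollary 4.4.4]{Co}, \cite[Theorem 2.2.1]{CEOP}}]\label{thm:env}
Let $\cU$ be a full monoidal subcategory of a tensor category $\mathscr A$, stable under duals, sums and summands. Assume that every object of $\mathscr A$ is a quotient of an object of $\cU$. Then, for any tensor category $\mathscr B$, restriction is an equivalence from exact monoidal functors $\mathscr A\to\mathscr B$ to faithful monoidal functors $\cU\to\mathscr B$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a datum $\cD_0=\cD_Q^{\Omega'}$ of type $\mathsf C$ over an untwisted simply-laced algebra, and normalize it with the orders $o_{ij}$. Put $\mathscr A=\gen{\cD_0}$. By Corollary~\ref{cor:gen} and Theorem~\ref{thm:env}, the equivalence $\cU_{\cD_0}\to\cU_\cD$ extends to an exact monoidal functor $\Phi\colon\mathscr A\to\gen\cD$. We show that $\Phi$ is an equivalence. Doing the same for $\cD'$ then proves existence.

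\smallskip
(a) \emph{$\Phi$ is fully faithful.} For $M,N\in\mathscr A$, Corollary~\ref{cor:gen} and its dual give exact sequences $A_1\to A_0\to M\to0$ and $0\to N\to B_0\to B_1$ with all $A_j,B_j$ in $\cU_{\cD_0}$. They compute $\Hom(M,N)$ from the spaces $\Hom(A_j,B_{j'})$, on which $\Phi$ is bijective.

\smallskip
(b) \emph{$\Phi$ preserves simplicity.} Suppose that $M$, $N$, $\Phi M$ and $\Phi N$ are simple, and that $M$ is real. By (a) and (R2), $\Phi M$ is real. Then $\Phi(M\nabla N)$ is the image of a non-zero map $\Phi M\tens\Phi N\to\Phi N\tens\Phi M$, so it is simple.

By (Q1) and induction on the height, $\Phi V$ is simple for every fundamental $V\in\mathscr A$. Every simple module is the head of a suitably ordered product of fundamental modules \cite{Kas}. A non-trivial one is thus of the form $V\nabla N$, where $N$ has fewer factors, and a second induction proves (b).

\smallskip
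(c) \emph{$\Phi$ is surjective on $\Ext^1$.} By adjunction, it suffices to treat a class $\xi\in\Ext^1(\Phi M,\one)$. Choose a surjection $A\to M$, where $A$ is a sum of products of modules $L_a^{(l)}$, and let $N$ be its kernel. By Proposition~\ref{prop:H}(iii) for $\cD$, we may increase the numbers $l$ until $\xi$ pulls back to zero on $\Phi A$. Then $\xi$ comes from $\Hom(\Phi N,\one)=\Hom(N,\one)$, so it is in the image of $\Phi$.

\smallskip
By (a)--(c), the essential image of $\Phi$ is stable under subquotients and extensions. It is also stable under products and duals, and it contains $\cD$. Hence it equals $\gen\cD$.

It remains to prove uniqueness. Let $\Psi$ carry $(\cD,\bR)$ to $(\cD',\bR')$. The isomorphisms $\Psi(L_i(z))\simeq L_i'(z)$ extend to all letters, compatibly with evaluations. Then $\Psi$ respects $\sharp$, and hence all crossings and caps. Each $\pi_p$ is a composite of these, multiplied by powers of differences of variables. So the map $H(X)\to H'(X)$ induced by $\Psi$ is $\theta$, and $\Psi$ restricts to the functor of Proposition~\ref{prop:U}. We have shown that every object of $\gen\cD$ is a quotient of an object of $\cU_\cD$. Hence Theorem~\ref{thm:env} gives uniqueness.
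\end{proof}

\section{Consequences}

\subsection{Duality functors}
The duality functor $\Fun_\cD$ of \cite{KKK1} (see also \cite{KKOP3}) is the tensor product, over the quiver Hecke algebra, with the sum of the modules $\widehat X$ for words $X$ of level $0$. The generators act on this sum by formulas that involve only the variables $z_s$, the normalized R-matrices and the orders of their poles.

\begin{corollary}\label{cor:F}\hfill
\begin{enumerate}[{\rm(i)}]
\item If $\cD$ is a strong datum of indecomposable type $A$, $D$ or $E$, then $\Fun_\cD\colon\Rep(R)\to\Ca_\cD$ is an equivalence.
\item For $X_N=A_N$ or $D_N$, there is a monoidal equivalence $\Phi\colon\Ca_{X_N^{(1)}}\to\Ca_{X_N^{(2)}}$ with $\Phi\circ\Fun_Q^{(1)}\simeq\Fun_Q^{(2)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Normalize all data by $\Rn$. If two data have the same orders, the equivalence of Theorem~\ref{thm:main} matches their bimodules. Being exact, it matches their duality functors.

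In (i), the poles of the R-matrices of $\cD$ orient the Dynkin diagram. By (Q2), some $\cD_Q$ has the same orders, and its functor is an equivalence. In (ii), both data give the quiver opposite to $Q$ by \cite{KKK2,KKKO2}. We apply Theorem~\ref{thm:main} to their enlargements $\cD^\Omega$, using a bijection between the two sets $\Omega$ that fixes $1$.
\end{proof}

\subsection{Classification}

\begin{theorem}\label{thm:class}
The following conditions are equivalent:
\begin{enumerate}[{\rm(a)}]
\item $\gf\simeq\g'_{\rm fin}$;
\item $\Ca_\g^0$ and $\Ca^0_{\g'}$ are monoidally equivalent;
\item $\Ca_\g$ and $\Ca_{\g'}$ are monoidally equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (a). Theorem~\ref{thm:main} gives (b) when applied to complete data, and (c) when applied to their enlargements $\cD^\Omega$.

Conversely, let $\Psi$ be an equivalence as in (b) or (c). Let $\cD=\{L_i\}$ be a complete datum for $\g$, and put $M_i=\Psi L_i$. By Corollary~\ref{cor:F}, $\Ext^1(L_i,L_i)$ is one-dimensional, and hence so is $\Ext^1(M_i,M_i)$.

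For a non-trivial simple module $M$, the deformation $M(z)$ is non-trivial modulo $z^2$, since its Drinfeld polynomials vary to first order. Thus $\Psi(L_i(z))$ and $M_i(z)$ are both universal deformations of $M_i$. They are therefore isomorphic up to an automorphism of $\ko[[z]]$.

Now $\de(L_i,N)$ is the order of the composite of generators of the two $\ko[[z]]$-modules of homomorphisms between $L_i(z)\tens N$ and $N\tens L_i(z)$. So $\de(M_i,\Psi N)=\de(L_i,N)$ for every simple $N$. By (R3), the vectors $\mathsf E(M_i)$ have the Cartan matrix of $\gf$ as their Gram matrix. They are thus roots in a single copy of the root lattice of $\g'_{\rm fin}$. Hence the root system of $\gf$ embeds in that of $\g'_{\rm fin}$. By symmetry, they are isomorphic.
\end{proof}

\subsection{The braid group action}
Let $\cD$ be a strong datum of indecomposable type $A$, $D$ or $E$. Its reflection $\mathcal S_i\cD=\{M_j\}_{j\in J}$ is defined by
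\[M_i=\D L_i,\qquad M_j=L_i\nabla L_j\ \text{ if }c_{ij}=-1,\qquad M_j=L_j\ \text{ if }c_{ij}=0.\]
It is a strong datum of the same type \cite{KKOP3}. For $c_{ij}=-1$, the inclusion $L_i\nabla L_j\subset L_j\tens L_i$ gives by adjunction
\begin{equation}\label{eq:back}
(L_i\nabla L_j)\nabla\D L_i\simeq L_j.
\end{equation}
Hence $\gen{\mathcal S_i\cD}=\gen\cD$.

\begin{theorem}\label{thm:braid}
There are monoidal autoequivalences $\mathcal T_i$ of $\gen\cD$ sending $\cD$ to $\mathcal S_i\cD$, together with monoidal isomorphisms
\[\mathcal T_i\mathcal T_j\simeq\mathcal T_j\mathcal T_i\quad(c_{ij}=0),\qquad\mathcal T_i\mathcal T_j\mathcal T_i\simeq\mathcal T_j\mathcal T_i\mathcal T_j\quad(c_{ij}=-1).\]
If $\cD$ is complete, they act on $\Ca^0_\g$.
\end{theorem}

\begin{proof}
Fix a normalization $\bR$ with $o_{ij}=0$ whenever $c_{ij}=0$. We shall equip $\mathcal S_i\cD$ with a normalization that has the same orders.

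\smallskip
\emph{Step 1: R-matrices for all simple modules.} Products of the $R_{a,b}(t)$ give intertwiners $L_X(t)\tens L_Y\to L_Y\tens L_X(t)$. They commute with all homomorphisms $L_X\to L_{X'}$, and likewise in $Y$. By adjunction, it suffices to check this for maps $L_X\to\one$. These factor through $H(X)\subset G(X)$, and a factor with an independent variable passes through every $\pi_p$ by \eqref{eq:pass} and the Yang--Baxter equation.

Every simple module in $\gen\cD$ is the image of a map $L_X\to L_{X'}$. We thus obtain R-matrices $R_{M,N}$ for all simple $M,N\in\gen\cD$, with $R_{N,M}(-t)R_{M,N}(t)=1$. Their products commute with all homomorphisms between products of simple modules. In particular, they satisfy \eqref{eq:ord}, and the family is determined by its restriction to any datum generating $\gen\cD$.

\smallskip
\emph{Step 2: orders.} Put $\wt L_{(i,m)}=(-1)^m\al_i$, and extend this additively to the modules $L_X$. By Proposition~\ref{prop:H}(ii), $\wt$ is well defined on their simple quotients. Define a bilinear form on the root lattice by
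\[\langle\al_i,\al_i\rangle=1,\qquad\langle\al_i,\al_j\rangle=o_{ji}\quad(i\ne j).\]
Then $\langle\al,\beta\rangle+\langle\beta,\al\rangle=(\al,\beta)$. For $n\gg0$ we have
\[\ord R_{M,\D^{2n}N}=-\langle\wt M,\wt N\rangle.\]
For letters this follows from \eqref{eq:ord}. It follows in general because the crossings involved are invertible, so that their orders add. Applying \eqref{eq:ord} to the strong datum $\mathcal S_i\cD$, we obtain
\[\ord R_{M_l,M_j}=\langle\wt M_j,\wt M_l\rangle=\langle s_i\al_j,s_i\al_l\rangle\qquad(j\ne l).\]

\smallskip
\emph{Step 3: the functors.} For an integral bilinear form $F$, define a new family with the properties of Step 1 by
\[R^F_{M,N}=t^{F(\al,\beta)}(-t)^{-F(\beta,\al)}R_{M,N},\qquad\al=\wt M,\quad\beta=\wt N.\]
Take $F_i=\ell_i\tens n_i$, where $\ell_i=(\,\cdot\,,\al_i)$ and $n_i=\langle\al_i,\,\cdot\,\rangle$. Direct calculation gives
\[\langle s_i\al,s_i\beta\rangle=\langle\al,\beta\rangle-F_i(\al,\beta)+F_i(\beta,\al).\]
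Hence $\ord R^{F_i}_{M_l,M_j}=o_{lj}$ for $j\ne l$.

We claim that $R^{F_i}_{M_j,M_j}(0)=\id$. This is clear unless $c_{ij}=-1$. In that case $F_i(\wt M_j,\wt M_j)=-o_{ij}$, so we need $R_{M_j,M_j}(0)=(-1)^{o_{ij}}\id$. The module $M_j(z)$ is the image of $r_{ij}(z-w)$ at $z=w$. So an equivalence carrying one normalized datum to another respects $M_j(z)$ and its R-matrices.

By Theorem~\ref{thm:main} for the subdatum $\{L_i,L_j\}$, we may therefore assume that $\Rn_{L_i,L_j}$ has no pole. Then $R_{ij}=f(t)\Rn$ with $\ord f=o_{ij}$, and the product of the dominant extremal vectors survives in $M_j$. Hence $R_{M_j,M_j}=g(t)f(t)f(-t)^{-1}\Rn$ with $g(0)=1$. This proves the claim.

Thus $\mathcal S_i(\cD,\bR):=(\mathcal S_i\cD,\bR^{F_i})$ is a normalized datum with the same orders. Let $\mathcal T_i$ be the equivalence carrying $(\cD,\bR)$ to it. As just observed, any equivalence that carries one normalized datum to another also carries their reflections to each other. Hence $\mathcal T_i\mathcal T_j$ carries $(\cD,\bR)$ to $\mathcal S_j\mathcal S_i(\cD,\bR)$, and similarly for longer products. By uniqueness, it remains to check the braid relations on normalized data.

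\smallskip
\emph{Step 4: the relations.} For distinct $i,j,l$, the module $L_i\tens L_j\tens L_l$ has a simple head. Indeed, by Corollary~\ref{cor:F} it corresponds to a module generated by its one-dimensional $e(i,j,l)$-component.

Let $c_{ij}=-1$. By \eqref{eq:back}, both triple products send $L_i$ to $\D L_j$ and $L_j$ to $\D L_i$. If $l\neq i$ is adjacent to $j$, they send $L_l$ to $(L_i\nabla L_j)\nabla L_l$ and to $L_i\nabla(L_j\nabla L_l)$, which are isomorphic. The case of $l$ adjacent to $i$ is symmetric, and the other $L_l$ are fixed. The normalization of $\mathcal S_i\mathcal S_j\mathcal S_i(\cD,\bR)$ is $\bR^F$ with
\[F=F_i+s_iF_j+s_is_jF_i=(\ell_i+\ell_j)\tens(n_i+n_j)-o_{ij}\,\ell_i\tens\ell_i-o_{ji}\,\ell_j\tens\ell_j.\]
Here we used $s_in_i=n_i-\ell_i$, $s_in_j=n_j-o_{ij}\ell_i$ and $o_{ij}+o_{ji}=-1$. This form is symmetric in $i$ and $j$.

Let $c_{ij}=0$. If $l$ is adjacent to both $i$ and $j$, both double products send $L_l$ to the head of $L_i\tens L_j\tens L_l\simeq L_j\tens L_i\tens L_l$. They clearly agree on the other modules of $\cD$. Both normalizations are $\bR^{F_i+F_j}$.
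\end{proof}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:gen}

In this section, $\g$ is untwisted and simply-laced. We use the Drinfeld generators $x^\pm_{i,k}$, $h_{i,k}$ and the series $\phi_i^\pm(u)$. A vector is \emph{singular} if it is killed by all $x^+_{i,k}$. Let $\mathcal Q$ be the class of quotients of finite sums of elementary modules. Note that duals and tensor products of elementary modules are elementary.

\subsection{Weyl modules}
For a dominant weight $\lambda$, let $W(\lambda)$ be the universal integrable module generated by a singular vector of weight $\lambda$. We use the following facts \cite{CP,Kas,BN,CM}.

The ring $A=\End W(\lambda)\simeq W(\lambda)_\lambda$ is the coordinate ring of the variety of Drinfeld polynomials of degree $\lambda$. The module $W(\lambda)$ is free of finite rank over $A$. Its fibre at any point is a suitably ordered product $V_1\tens\cdots\tens V_r$ of the corresponding fundamental modules, generated by the product of their highest weight vectors. The fibre at a general point is simple.

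\begin{lemma}\label{lem:hw}
A module in $\Ca_\g$ generated by singular vectors belongs to $\mathcal Q$.
\end{lemma}

\begin{proof}
It suffices to treat $W(\lambda)/\mathfrak n^lW(\lambda)$ for a maximal ideal $\mathfrak n\subset A$. Let $V_1\tens\cdots\tens V_r$ be the fibre at $\mathfrak n$, and put $P=V_1(z_1)\tens\cdots\tens V_r(z_r)$. The highest weight vector of $P$ gives a map $\Ob\tens_AW(\lambda)\to P$. It is surjective by Nakayama's lemma, and hence bijective, since the ranks agree. The ring $\Ob/\mathfrak n^l\Ob$ is free of finite rank over $A/\mathfrak n^l$. So our module is a summand of $P/\mathfrak n^lP$, which lies in $\mathcal Q$.
\end{proof}

\begin{lemma}\label{lem:subq}
Every $M\in\Ca_\g$ is a subquotient of a module $Y\in\Ca_\g$ generated by singular vectors.
\end{lemma}

\begin{proof}
It suffices to show that each matrix coefficient $f$ of $M$ is a matrix coefficient of such a $Y$. Let $W_0$ be the finite Weyl group. Choose a finite set $\Lambda$ of dominant weights, closed downwards, such that the weights of $M$ lie in $W_0\Lambda$. We argue by induction on $|\Lambda|$.

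Let $\bar U$ be the quotient of $U$ whose modules are the weight modules with weights in $W_0\Lambda$. Let $\lambda\in\Lambda$ be maximal, and let $e\in\bar U$ be the projector onto the weight $\lambda$. By the universal property, $\bar Ue=W(\lambda)$ and $e\bar Ue=A$. The Chevalley anti-involution shows that $e\bar U$ is free over $A$ of the same rank. The map
\[B:=\bar Ue\tens_Ae\bar U\to\End_AW(\lambda)\]
is thus a map between free modules of equal rank. It is surjective at a general point, where the fibre is simple. Hence it is injective.

The functional $x\tens y\mapsto f(xy)$ on $B$ kills $\mathfrak aB$, where $\mathfrak a\subset A$ is the annihilator of $M_\lambda$. By the Artin--Rees lemma, it extends to a functional on $\End_AW(\lambda)$ that kills $\mathfrak a^l\End_AW(\lambda)$ for some $l$. This extension defines a matrix coefficient $g$ of $W(\lambda)/\mathfrak a^lW(\lambda)$ such that $f-g$ kills $\bar Ue\bar U$. Then $f-g$ is a matrix coefficient of a finite-dimensional module with weights in $W_0(\Lambda\setminus\{\lambda\})$, and the induction hypothesis applies.
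\end{proof}

\subsection{Singular vectors in tensor products}
Let $U_\beta$ denote the classical weight spaces of $U$. For $\beta>0$, the space $U_\beta$ kills singular vectors. With the standard choice of Drinfeld generators, we have \cite[\S7]{Da}
\begin{equation}\label{eq:cop}
\begin{aligned}
\Delta(h_{i,k})&\in h_{i,k}\tens1+1\tens h_{i,k}+\textstyle\sum_{\beta>0}U_{-\beta}\tens U_\beta,\\
\Delta(x^+_{i,k})&\in x^+_{i,k}\tens1+\textstyle\sum_{\beta>0}U_{\al_i-\beta}\tens U_\beta,\\
\Delta(x^-_{i,k})&\in1\tens x^-_{i,k}+\textstyle\sum_{\beta>0}U_{-\beta}\tens U_{\beta-\al_i}.
\end{aligned}
\end{equation}
Here $x^+_{i,0}=e_iK_i$ and $x^-_{i,0}=K_i^{-1}f_i$. The last two formulas follow from their case $k=0$ by taking brackets with $h_{i,\pm1}$. In particular, a product of singular vectors is singular, and $\phi_i^\pm(u)$ acts on it as $\phi_i^\pm(u)\tens\phi_i^\pm(u)$.

Call $N\in\Ca_\g$ \emph{pointed} if it has a weight space $N_\mu=\ko n\neq0$ such that all its weights are $\le\mu$. The \emph{top component} of a vector in $N\tens Y$ is its component in $N_\mu\tens Y$.

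\begin{lemma}\label{lem:step}
Let $v$ be a singular vector of $B\in\Ca_\g$, and fix $i$ and $k$. Then there are a pointed module $N$ and a singular vector in $N\tens B$ with top component $n\tens x^-_{i,k}v$.
\end{lemma}

\begin{proof}
For $f\in\ko[u^{\pm1}]$, let $x(f)$ be the constant term of $f(u)\sum_lx^-_{i,l}u^l$. Let $w$ be a singular vector in any module. By the Drinfeld relation for $[x^+,x^-]$, the vector $x(f)w$ is singular if and only if
\[f(u)\phi_i^+(u)w=f(u)\phi_i^-(u)w.\]

The $f$ with $x(f)B=0$ form a non-zero ideal, as one sees by taking brackets with $h_{i,\pm1}$. Let $p(u)$ be its polynomial generator with $p(0)=1$. Then $p\,\phi_i^+v=p\,\phi^-_iv$. Choose $l>0$ such that $p_1(u)=p(q^{2l}u)$ is coprime to $p(u)$.

Let $N$ be a simple module whose $i$-th Drinfeld polynomial is $\prod_{j=0}^{l-1}p(q^{2j+1}u)$. Then $\phi_i^\pm(u)$ act on $n$ by the two expansions of a constant multiple of $p/p_1$. Hence $p_1\phi_i^+$ and $p_1\phi_i^-$ agree on $n\tens v$. Choose $f$ with
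\[f\equiv0\pmod{p_1},\qquad f\equiv u^{-k}\pmod p.\]
Then $x(f)(n\tens v)$ is singular. By \eqref{eq:cop}, its top component is $n\tens x(f)v=n\tens x^-_{i,k}v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
By Lemma~\ref{lem:subq}, it suffices to show that $M\in\mathcal Q$ whenever $M$ is a submodule of a module $Y$ generated by singular vectors.

For a pointed $N$, let $Y_N\subset Y$ be the subspace of those $y$ for which $n\tens y$ is the top component of a singular vector in $N\tens Y$. It contains the singular vectors of $Y$, and $Y_N\subset Y_{N'\tens N}$ for every pointed $N'$. Choose $N$ with $\dim Y_N$ maximal. Lemma~\ref{lem:step}, applied to $B=N\tens Y$, and \eqref{eq:cop} show that $Y_N$ is stable under all $x^-_{i,k}$. Hence $Y_N=Y$.

Divide $N$ by its largest submodule not containing $n$. This preserves the equality $Y_N=Y$, and now the singular vectors of $N$ are the multiples of $n$. So $N$ has a simple socle containing $n$, and $\D N$ is generated by its highest weight vector. By Lemma~\ref{lem:hw} and duality, $N$ embeds in a sum $A_1$ of elementary modules.

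We claim that every non-zero singular vector $w=\sum_\eta w_\eta$ in a product $N\tens Z$ has a non-zero top component. Here $w_\eta\in N_\eta\tens Z$. Take $\eta$ maximal with $w_\eta\ne0$. By \eqref{eq:cop}, the component of $x^+_{i,k}w$ in $N_{\eta+\al_i}\tens Z$ is $(x^+_{i,k}\tens1)w_\eta$. So $w_\eta$ is killed by all $x^+_{i,k}\tens1$, which forces $\eta=\mu$.

Now let $y\in M$, and choose a singular $w\in N\tens Y$ with top component $n\tens y$. Its image in $N\tens(Y/M)$ is singular with zero top component, so it vanishes. Thus $w\in N\tens M$. By Lemma~\ref{lem:hw}, $Uw$ is a quotient of a sum $A_2$ of elementary modules. The resulting map $A_2\to A_1\tens M$ is adjoint to a map
\[\D^{-1}A_1\tens A_2\to M.\]
The image of this map contains $(\xi\tens1)w$ for every linear form $\xi$ on $A_1$, and in particular it contains $y$. Letting $y$ run over a basis of $M$, we obtain $M\in\mathcal Q$.
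\end{proof}

\end{document}
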